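# Large-scale boundary regularity of every order under ergodicity alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bella, Fischer, Josien and Raithel proved large-scale $C^{1,\alpha}$ regularity up to the boundary for random elliptic operators, assuming a spectral gap inequality and a $C^{1,1}$ domain. We prove it for every stationary ergodic uniformly elliptic system, on $C^{1,\mathrm{Dini}}$ domains. We also prove boundary excess decay of every order with the sharp integer exponent, with no further regularity of the boundary. Under the spectral gap inequality, our minimal radius still has stretched exponential moments.

## 1. Introduction

### Setting

Let $d\ge2$. Let $a$ be a jointly measurable, stationary, ergodic coefficient field on $\mathbb R^d$ with $|ae|\le|e|$ and $e\cdot ae\ge\lambda|e|^2$. Put $a^\varepsilon=a(\cdot/\varepsilon)$. No symmetry or continuity is assumed.

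Systems are allowed, although we use scalar notation. For systems, $e_i$ runs through a basis of the space of gradients, $\partial_ih$ is the corresponding component of $\nabla h$, and constants also depend on the number of equations.

Given an open set $\Omega$, write
$$\|f\|_{x,r}=\Big(|B_r|^{-1}\int_{\Omega\cap B_r(x)}|f|^2\Big)^{1/2},\qquad \|f\|_r=\|f\|_{0,r}.$$
A *solution in a ball $B$* is a function $u\in H^1(B)$ with $\nabla\cdot a^\varepsilon\nabla u=0$ in $\Omega\cap B$ and $\chi u\in H^1_0(\Omega)$ for all $\chi\in C_c^\infty(B)$. Thus solutions are extended by zero outside $\Omega$. For $B=\mathbb R^d$ we require only $u\in H^1_{\rm loc}$.

By [GNO, Lemma 1], there are correctors $\phi_i$ and skew-symmetric $\sigma_i$ whose gradients are stationary, centered and have second moments at most $C(d,\lambda)$, such that
$$\mathsf q_i:=a(e_i+\nabla\phi_i)=\bar ae_i+\nabla\cdot\sigma_i,\qquad-\Delta\sigma_{ijl}=\partial_j\mathsf q_{il}-\partial_l\mathsf q_{ij}.\tag{1.1}$$
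Let $\Xi$ collect these correctors for $a$ and $a^*$. Let $\mu$ be the sum of the spectral measures of the components of $\nabla\Xi$. Set
$$\gamma(t)=\int(1+t|\xi|)^{-1/2}\,d\mu(\xi),\qquad \operatorname{osc}(t,y)=\frac1t\inf_c\big(\operatorname{avg}_{B_t(y)}|\Xi-c|^2\big)^{1/2}.$$
Ergodicity gives $\mu(\{0\})=0$, so $\gamma(t)\to0$ as $t\to\infty$.

The following optional hypothesis is used only for moment bounds.

**(Q)** For some $C_Q\ge1$ and all $p\ge2$, $t\ge1$, we have $\|\operatorname{osc}(t,0)\|_{L^p(\mathbb P)}\le C_Q\,p^{C_Q}t^{-1/C_Q}$.

It holds under the assumptions of [BFJR], namely a spectral gap and $d\ge3$. In that case $\sup_{t\ge1}\operatorname{avg}_{B_t}|\Xi|^2$ has stretched exponential moments ([FN], as quoted in [BFJR, Appendix B]).

Call a random radius $r_*\ge\varepsilon$ *admissible* if, with constants independent of $\varepsilon$ and of the base point,

- $\mathbb P(r_*>\varepsilon t)\le C\gamma(\sqrt t)$ for $t\ge C$, and
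- under (Q), also $\mathbb P(r_*>\varepsilon t)\le C\exp(-t^{1/C}/C)$.

In particular, $r_*/\varepsilon$ is almost surely finite and uniformly tight.

### Previous results

Let $\Phi_e$ be the $a^\varepsilon$-harmonic function in a bounded domain $\Omega$ with boundary values $e\cdot x$. In the notation of [BFJR], $\Phi_e=e\cdot(x+\phi^\varepsilon-\varepsilon\theta^\varepsilon)$. The main theorem of [BFJR] assumes a spectral gap, $d\geq 3$ and $\partial\Omega\in C^{1,1}$. For $\alpha<1$ and $r_*\le r\le R\le c$ it gives
$$\|\nabla u\|_{x_0,r}\le C\|\nabla u\|_{x_0,R},\qquad\inf_e\|\nabla u-\nabla\Phi_e\|_{x_0,r}\le C\big((r/R)^\alpha+r\big)\|\nabla u\|_{x_0,R},\tag{1.2}$$
where $r_*/\varepsilon$ has stretched exponential moments.

The other boundary results known to me also need a rate of homogenization or periodicity.

- Fischer and Raithel [FR] construct the half-space corrector and prove $C^{1,\alpha}$ regularity at a flat boundary. They assume $\sum_nn\,\delta_{2^n}^{1/3}<\infty$, where $\delta_r=r^{-1}(\operatorname{avg}_{B_r}|(\phi,\sigma)|^2)^{1/2}$.
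- Armstrong, Kuusi and Mourrat [AKM, §3.5] prove Lipschitz estimates in $C^{1,\beta}$ domains and $C^{k,1}$ estimates in half-balls, under finite range of dependence. See [AM, WX] for related quantitative results.
- For periodic coefficients, the Lipschitz estimate of Avellaneda and Lin [AL] was extended to $C^{1,\mathrm{Dini}}$ domains by Lee [L], and to domains that are rough below scale $\varepsilon$ by Zhuge [Z].

In the interior, Gloria, Neukamm and Otto [GNO] obtain $C^{1,\alpha}$ regularity, $\alpha<1$, from ergodicity alone. The higher-order theory of Fischer and Otto [FO] requires $\sum_n\sup_{r\ge2^n}\delta_r<\infty$.

### New results

A *Dini modulus* is a nondecreasing function $\omega\geq0$ with $\int_0^1\omega(s)\,ds/s<\infty$. Put $\omega^*(r)=r\int_r^1\omega(s)s^{-2}ds$.

**Theorem 1.** *Let $\Omega$ be a bounded $C^1$ domain whose unit normal has a concave Dini modulus of continuity $\omega$. There are $c,C>0$, depending only on $d,\lambda,\Omega,\omega$, with the following property. For each $\varepsilon>0$ and $x_0\in\overline\Omega$ there is an admissible $r_*$ such that, almost surely, for $r_*\le r\le R\le c$ and every solution $u$ in $B_R(x_0)$,*
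$$\|\nabla u\|_{x_0,r}\le C\|\nabla u\|_{x_0,R},\qquad\inf_e\|\nabla u-\nabla\Phi_e\|_{x_0,r}\le C\Big(\frac rR+\omega^*(r)\Big)\|\nabla u\|_{x_0,R}.$$

For $C^{1,1}$ domains, $\omega^*(r)=Cr\log(1/r)\le C_\alpha(r/R)^\alpha$. So Theorem 1 contains (1.2), including its moment bound. The Dini condition cannot be dropped, since the Lipschitz estimate fails in general $C^1$ domains even for the Laplacian.

The second theorem treats all orders, in two situations.

- **Interior case:** $\Omega=\Gamma=\mathbb R^d$.
- **Boundary case:** $\Gamma=\{x\cdot\nu>0\}$ with $|\nu|=1$, and $\Omega$ is any deterministic open set such that, for a Dini modulus $\omega$ and all $\varepsilon\le r\le1$,
$$B_r\cap\{x\cdot\nu>\varepsilon+r\omega(r)\}\subset B_r\cap\Omega\subset\{x\cdot\nu>-\varepsilon-r\omega(r)\}.$$

Let $\mathcal P_k$ be the space of $\bar a$-harmonic polynomials of degree at most $k$ that vanish on $\partial\Gamma$.

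**Theorem 2.** *Let $k\ge0$. There are $C=C(d,\lambda,k)$, $\bar R=\bar R(d,\lambda,k,\omega)>0$ and an admissible $r_*$ such that the following holds almost surely when $r_*\le\bar R$. There is a linear map $\Psi$ from $\mathcal P_k$ to solutions in $B_{\bar R}$ with these properties.*

*(a) $\|\Psi P-P\|_r\le\frac1{10}\|P\|_r$ for $r_*\le r\le\bar R$.*

*(b) For $r_*\le R\le\bar R$ and every solution $u$ in $B_R$, there is $P\in\mathcal P_k$ such that, for all $r_*\le r\le R$,*
$$\|u-\Psi P\|_r\le C\Big(\frac rR\Big)^{k+1}\|u\|_R,\qquad\|\nabla(u-\Psi P)\|_r\le C\Big(\frac rR\Big)^k\|\nabla u\|_R.$$

*(c) If $\Omega=\Gamma$, then $\bar R=\infty$, and $\|\Psi P-P\|_r=o(r^{\deg P})$ as $r\to\infty$. Every global solution with $\liminf_{R\to\infty}R^{-k-1}\|u\|_R=0$ belongs to $\Psi\mathcal P_k$.*

*The same $r_*$, $\bar R$ and $\Psi$ serve for all smaller values of $k$.*

The case $k=0$ is the Lipschitz estimate. The exponents in (b) are optimal already for constant coefficients.

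Part (c) removes the summability hypotheses from the existence of corrected polynomials, and from the Liouville theorems, in [FR] and [FO]. For uniformly elliptic fields it settles the version of [BDKY, Question 5] that was partially answered in [GNO, FO].

Exceptional null sets may depend on $\varepsilon$, the base point and the domain. We do not optimize the stretched exponential exponent.

### Method

The homogenization errors on the scales $K^n$ need not be summable. However, they are always *square* summable if each scale is given its own effective coefficient. We expand the change of the Taylor coefficients of a solution between consecutive scales to second order. The quadratic terms are summable. The linear terms are martingale differences, up to telescoping and summable terms.

Several ingredients adapt known ideas:

- square summability after subtracting affine functions (Dorronsoro [D]);
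- martingale approximation (Gordin [G]; Jones, Kaufman, Rosenblatt and Wierdl [JKRW]);
- local effective coefficients defined by averaged fields and fluxes, as in [BFJR2];
- second-order accuracy of the homogenization commutator [DGO];
- asymptotic integration under square-integrable perturbations (Hartman and Wintner [HW]).

## 2. The probabilistic estimate

In Sections 2–4 we rotate so that $\nu=e_d$ and measure lengths in units of $\varepsilon$. If $\Omega=\Gamma$, take $\omega=0$. An integer $K\ge4$ will be fixed in Lemma 4.

Fix a radial $\rho\in C_c^\infty(B_1)$ with $\int\rho=1$, and put
$$\Xi_n=K^{-n}\Xi(K^n\cdot),\qquad m_n=\int\rho\nabla\Xi_n,\qquad\ell_n=\Xi_n-m_nx-\int\rho\,\Xi_n.$$
We regard $\ell_n$, together with its trace on $\Pi=\{x_d=0\}$, as an element of
$$\mathcal H=H^{3/4}(B_2)\times H^{1/2}(B_2\cap\Pi).$$
Define
$$\omega_n=\omega(\varepsilon K^n)+K^{-n/2},\qquad S_n=B_1\cap\{|x_d|<3\omega_n\},\qquad\eta_n^2=\|\ell_n\|_{\mathcal H}^2+\omega_n+\int_{S_n}|\nabla\ell_n|^2.$$
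Given $\bar R\ge\varepsilon$, let $N$ be the least integer with $\varepsilon K^N\ge2\bar R$. If $\Omega=\Gamma$, put $\bar R=N=\infty$. When $\bar R<\varepsilon$, Theorem 2 is vacuous.

**Lemma 3.** *Let $\Lambda(m)$ be a deterministic linear map from $\mathcal H$ to square matrices, bounded and Lipschitz in $m$ in operator norm. Put $L_n=\Lambda(m_n)\ell_n$. Let $0<\delta<1$, and, if $\Omega\neq\Gamma$, let $\bar R$ be small depending on $\delta$ and $\omega$. Let $n_*=n_*(\delta)$ be the least $n_0\ge0$ such that*
$$\sup_{n\ge n_0}|m_n|\le\delta,\qquad\sum_{n_0\le n\le N}\eta_n^2\le\delta^2,\qquad\sup_{n_0\le n\le n'}|(I+L_n)\cdots(I+L_{n'})-I|\le\delta.\tag{2.1}$$
*Then $\varepsilon K^{n_*}$ is admissible. So is $\varepsilon\inf\{t_0\ge1:\operatorname{osc}(t,0)\le\delta\text{ for all }t\ge t_0\}$.*

**Proof.** *Step 1: square summability.* Let $f$ be a component of $\Xi$ and put $E_\xi=e^{i\xi\cdot x}/|\xi|$. The field $\nabla f$ is stationary and curl-free, with no spectral mass at $0$. Its spectral representation is therefore $\nabla f=\int\nabla E_\xi\,\mathcal Z(d\xi)$, where $\mathcal Z$ is an orthogonal random measure with control measure $\mu_f\le\mu$.

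Let $\mathcal T$ be a bounded linear map from $H^1$ of a ball to a Hilbert space, and suppose it annihilates constants. Expanding in an orthonormal basis gives
$$\mathbb E\|\mathcal Tf\|^2=\int\|\mathcal TE_\xi\|^2\,d\mu_f.$$
We call $\mathcal TE_\xi$ the multiplier. In particular,
$$\mathbb E\operatorname{osc}(t,y)^2\le C\gamma(t).\tag{2.2}$$

The multiplier of $\ell_n$ has the form $\Theta(K^n\xi)$, where
$$\|\Theta(\xi)\|_{\mathcal H}\le C\vartheta(|\xi|),\qquad\vartheta(s)=\min(s,s^{-1/4}).$$
For $|\xi|\le1$ this holds because affine functions are annihilated. For $|\xi|\ge1$ it follows from $\|E_\xi\|_{\mathcal H}\le C|\xi|^{-1/4}$ and the decay of the Fourier transform of $\rho$. Moreover,
$$\sum_n\vartheta(K^ns)\le C,\qquad\sum_{n\ge n_0}\vartheta(K^ns)^2\le C(1+K^{n_0}s)^{-1/2}.\tag{2.3}$$
Hence $A_n=\sum_{i\ge n}\ell_i$ converges in $L^2(\mathbb P;\mathcal H)$, and $\ell_n=A_n-A_{n+1}$.

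*Step 2: martingales.* Enlarge the probability space by independent variables $t_n$, uniform on $\{0,\dots,K-1\}^d$ and independent of $a$. Put
$$c_0=0,\qquad c_{n+1}=c_n-K^nt_n,\qquad\square_n=c_n+[0,K^n)^d.$$
These cubes are nested and contain $0$. Let $\tilde A_n$ be the average over $\square_n$ of the stationary extension of $A_0$. Let $\tilde m_n$ be the average of $\nabla\Xi$ over $\square_n$.

The $\sigma$-fields $\mathcal G_n=\sigma(a(c_n+\cdot),t_n,t_{n+1},\dots)$ decrease. By stationarity, $a(c_{n+1}+\cdot)$ is independent of the whole sequence $(t_i)$. Given $\mathcal G_{n+1}$, the position of $\square_n$ among the $K^d$ children of $\square_{n+1}$ is thus uniform. So $\tilde A_n$ and $\tilde m_n$ are reverse martingales.

Put $G_n=A_n-\tilde A_n$. Given the cubes, its multiplier is
$$\sum_{i\ge n}\Theta(K^i\xi)-\big(\operatorname{avg}_{\square_n}e^{i\xi\cdot y}\big)\sum_{i\ge0}\Theta(K^i\xi).$$
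The average is both $1+O(K^n|\xi|)$ and $O((K^n|\xi|)^{-1})$. So this multiplier has norm at most $C\vartheta(K^n|\xi|)$. The same bound holds for $m_n-\tilde m_n$ and $m_n-\tilde m_{n+1}$. Set
$$\beta_n=\|\ell_n\|_{\mathcal H}+\|G_n\|_{\mathcal H}+\|G_{n+1}\|_{\mathcal H}+|m_n-\tilde m_n|+|m_n-\tilde m_{n+1}|.$$
By (2.3) and Doob's inequality for $\tilde m_n$,
$$\mathbb E\sum_{n\ge n_0}\beta_n^2+\mathbb E\sup_{n\ge n_0}|m_n|^2\le C\gamma(K^{n_0}).\tag{2.4}$$

*Step 3: products.* Define
$$d_n=\Lambda(\tilde m_{n+1})(\tilde A_n-\tilde A_{n+1}),\qquad g_n=\Lambda(\tilde m_n)G_n.$$
Then $d_n$ is $\mathcal G_n$-measurable, $\mathbb E[d_n\mid\mathcal G_{n+1}]=0$, and $|d_n|+|g_n|+|g_{n+1}|\le C\beta_n$. Since $\Lambda$ is Lipschitz,
$$L_n=d_n+g_n-g_{n+1}+O(\beta_n^2).$$

Fix $n_1\ge n_0$ and a small $\delta'>0$. Let $W_{n_1+1}=I$ and $W_n=(I+d_n)W_{n+1}$. This is a martingale as $n$ decreases. Stop it when $|W_n-I|$ first exceeds $\delta'$. Orthogonality of the stopped increments and (2.4) show that, outside an event of probability $C\delta'^{-2}\gamma(K^{n_0})$,
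$$\max_{n_0\le n\le n_1}|W_n-I|\le\delta',\qquad\sum_{n\ge n_0}\beta_n^2\le\delta'^2.$$
When these bounds hold, $V_n=(I+g_n)W_n$ satisfies $|V_n-I|\le C\delta'$ and $(I+L_n)V_{n+1}=V_n(I+O(\beta_n^2))$. Hence, for $n_0\le n\le n'\le n_1$,
$$(I+L_n)\cdots(I+L_{n'})=V_n\prod_{i=n}^{n'}\big(I+O(\beta_i^2)\big)\,V_{n'+1}^{-1}=I+O(\delta').$$
Take $\delta'=\delta/C$ and let $n_1\to\infty$. The last condition in (2.1) then fails with probability at most $C_\delta\gamma(K^{n_0})$. That condition depends only on $a$, not on the cubes.

*Step 4: strips.* Caccioppoli's inequality for the equations (1.1) gives
$$\operatorname{avg}_{B_t(y)}|\nabla\Xi|^2\le C\big(1+\operatorname{osc}(4t,y)^2\big).\tag{2.5}$$
For $n\le N$, let $Z_n$ be the average of $\operatorname{osc}(4K^{n/2},y)^2$ over $y\in K^nS_n+B_{K^{n/2}}$. This set has volume at most $C\omega_nK^{nd}$. Integrating (2.5) over it yields
$$\eta_n^2\le\|\ell_n\|_{\mathcal H}^2+C\omega_n(1+|m_n|^2+Z_n).$$
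By the Dini condition, $\sum_{n_0\le n\le N}\omega_n$ is as small as we wish if $\bar R$ is small and $n_0\ge C_\delta$. By (2.2), $\mathbb EZ_n\le C\gamma(K^{n_0/2})$ for $n\ge n_0$.

Markov's inequality and Steps 2–3 now give $\mathbb P(n_*>n_0)\le C_\delta\gamma(K^{n_0/2})$ for $n_0\ge C_\delta$. This is the first tail bound. For the second radius in the lemma, use (2.4) and $\operatorname{osc}(K^n,0)\le C(|m_n|+\|\ell_n\|_{\mathcal H})$.

*Step 5: moments under (Q).* We have $|m_n|+\|\ell_n\|_{L^2(B_3)}\le C\operatorname{osc}(3K^n,0)$. Interpolation, and the trace theorem applied after a cutoff of width $s\le1$, give
$$\|\ell_n\|_{\mathcal H}\le C\|\ell_n\|_{L^2(B_3)}^{1/4}\|\ell_n\|_{H^1(B_3)}^{3/4}+C\|\nabla\ell_n\|_{L^2(B_3\cap\{|x_d|<s\})}+\frac Cs\|\ell_n\|_{L^2(B_3)}.$$
Take $s=K^{-n/(2C_Q)}$ and bound the gradients using (2.5) with $t=1$. With $Z_n=0$ for $n>N$, hypothesis (Q) gives
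$$\Big\|\sum_{n\ge n_0}\big(\|\ell_n\|_{\mathcal H}+|m_n|+Z_n\big)\Big\|_{L^p(\mathbb P)}\le Cp^CK^{-n_0/C}.$$
If this sum is small and $n_0\ge C_\delta$, all the required conditions hold, because $|L_n|\le C\|\ell_n\|_{\mathcal H}$. Markov's inequality, optimized in $p$, gives the stretched exponential tail. ∎

## 3. Passing from one scale to the next

This section is deterministic. Fix a degree $j\in\{1,\dots,k+1\}$.

Let $\mathbb X$ be the space of polynomials of degree at most $j$ that have degree at most one in $x_d$ and vanish on $\partial\Gamma$. It is spanned by monomials, and we give it the Euclidean norm of the coefficients. Let $\pi h\in\mathbb X$ be the corresponding part of the Taylor series of $h$ at $0$.

For a constant elliptic $b$, the map $\pi$ is a bijection onto $\mathbb X$ from the $b$-harmonic polynomials of degree at most $j$ that vanish on $\partial\Gamma$. Indeed, the equation determines the coefficients of $x_d^2,x_d^3,\dots$ recursively. The inverse $h_b$ preserves homogeneity and is smooth in $b$.

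Put $\mathsf Dv=K^jv(\cdot/K)$, and let $\|\cdot\|$ be the norm of $L^2(B_1)$. An *$n$-solution* is a solution in $B_1$ for the coefficient $a(K^n\cdot)$ and the set $K^{-n}\Omega$. Thus $\mathsf D$ maps $n$-solutions to $(n-1)$-solutions.

**Lemma 4.** *There are $K,c_0,C$, depending only on $d,\lambda,k$, and the following deterministic objects, smooth in $m$ near $0$:*

- *a constant coefficient $b(m)$ with $b(0)=\bar a$;*
- *a bounded linear map $T(m):L^2(B_1)\to\mathbb X$;*
- *a bounded linear map $\Lambda_j(m):\mathcal H\to\operatorname{End}\mathbb X$.*

*Write $b_n=b(m_n)$ and $T_n=T(m_n)$. If $n\le N$ and $|m_n|+\eta_n\le c_0$, there is a linear map $U_n$ from $\mathbb X$ to $n$-solutions such that, for all $p\in\mathbb X$ and all $n$-solutions $v$:*

1. $\|U_np-1_\Gamma h_{b_n}p\|\le C\eta_n|p|$, *and* $T_n(1_\Gamma h_{b_n}p)=p$;
2. $|(T_{n-1}\mathsf D-\mathsf DT_n)v|\le C\eta_n\|v\|$;
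3. $|(T_{n-1}\mathsf D-\mathsf DT_n)U_np-(\Lambda_j(m_n)\ell_n)p|\le C\eta_n^2|p|$;
4. $\|\mathsf Dv\|\le\frac12\|v\|+C|T_nv|$.

**Proof.** We drop the index $n$, also from $\omega_n$, and write $a,\Omega$ for the rescaled objects. In the boundary case,
$$B_1\cap\{x_d>\omega\}\subset B_1\cap\Omega\subset\{x_d>-\omega\}.$$
For functions, $O(\cdot)$ refers to the $L^2$ norm.

*Step 1: the local effective coefficient.* Insert $\Xi_n=\text{const}+mx+\ell$ into (1.1). This gives
$$a(\mathsf Pe_i+\nabla\ell_i^\phi)=\mathsf Qe_i+\nabla\cdot\ell_i^\sigma,$$
where $\mathsf P-I$ and $\mathsf Q-\bar a$ are linear in $m$. Put $b=\mathsf Q\mathsf P^{-1}$, which is elliptic for small $m$. Taking linear combinations, and doing the same for $a^*$, we obtain
$$a(e_i+\nabla\varphi_i)=be_i+\nabla\cdot\varsigma_i,\qquad a^*(e_l+\nabla\varphi_l')=b'e_l+\nabla\cdot\varsigma_l'.\tag{3.1}$$
The fields $\varphi,\varsigma,\varphi',\varsigma'$ are linear in $\ell$, with coefficients smooth in $m$. Their gradients have zero $\rho$-average, and $\varsigma,\varsigma'$ are skew.

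We use two facts. First, for $\psi\in C_c^\infty(B_1)$,
$$\Big|\int\psi f\nabla g\Big|+\Big|\int_\Gamma\psi f\nabla g\Big|\le C_\psi\|f\|_{H^{3/4}(B_2)}\|g\|_{H^{3/4}(B_2)}.\tag{3.2}$$
This follows from $H^{1/4}$–$H^{-1/4}$ duality, since multiplication by $1_\Gamma$ is bounded on $H^{1/4}(\mathbb R^d)$. Second, if $g,\Sigma\in H^1(B_1)$, $\Sigma$ is skew, and one of the two has compact support, then
$$\int\nabla g\cdot(\nabla\cdot\Sigma)=0.\tag{3.3}$$

Evaluate $\int\rho\,(e_l+\nabla\varphi_l')\cdot a(e_i+\nabla\varphi_i)$ using the first equation in (3.1). The terms linear in $\ell$ vanish. By (3.3) and (3.2), the result is
$$e_l\cdot be_i-\int\varphi_l'\nabla\rho\cdot(\nabla\cdot\varsigma_i)=e_l\cdot be_i+O(\eta^2).$$
The second equation gives $b'e_l\cdot e_i+O(\eta^2)$ in the same way. Therefore
$$|b'-b^*|\le C\eta^2.\tag{3.4}$$

*Step 2: two-scale functions with zero boundary values.* In the boundary case, let a hat denote a fixed bounded linear extension of the trace, from $H^{1/2}(B_2\cap\Pi)$ to $H^1(\mathbb R^d)$. So $\hat\varphi,\hat\varphi',\hat\varsigma$ have $H^1$ norm at most $C\eta$. Let $\zeta(x_d)$ vanish for $x_d\le2\omega$, equal $1$ for $x_d\ge3\omega$, and satisfy $|\zeta'|\le C/\omega$. Put $B'=B_1\cap\{x_d>-3\omega\}$.

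In the interior case, take all hatted functions to be $0$, $\zeta=1$ and $B'=B_1$.

For a smooth $h$ vanishing on $\partial\Gamma$, set
$$f=h+(\varphi_i-\hat\varphi_i)\partial_ih,\qquad\tilde h=\zeta f.$$
On $B'$ we have
$$\nabla\tilde h=(e_i+\nabla\varphi_i)\partial_ih+J_h+s_h,\qquad J_h=\varphi_i\nabla\partial_ih-\nabla(\hat\varphi_i\partial_ih),\quad s_h=\nabla((\zeta-1)f).$$
The definition of $\eta$ gives $J_h=O(\eta)$ and $\|\nabla f\|_{L^2(S)}\le C_h\eta$. In the boundary case $f$ has zero trace on $\Pi$. Poincaré's inequality on vertical segments then gives $s_h=O(\eta)$ on $B'$. Moreover $s_h$ vanishes on $B'\setminus S$. By (3.1),
$$a\nabla\tilde h=b\nabla h+\nabla\cdot(\varsigma_i\partial_ih)-\varsigma_i\nabla\partial_ih+a(J_h+s_h)\quad\text{on }B'.\tag{3.5}$$

Take $h=h_bp$ with $|p|\le1$. Let $Up$ be $a$-harmonic in $\Omega\cap B_1$, with $Up-\tilde h\in H^1_0(\Omega\cap B_1)$. The first two terms on the right of (3.5) are divergence-free, so $\|Up-\tilde h\|_{H^1}\le C\eta$. This proves the estimate in (1). It also shows that, on $B'$,
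$$\nabla Up=\nabla h+\nabla\varphi_i\,\partial_ih+O(\eta),\qquad a\nabla Up=b\nabla h+\nabla\cdot(\varsigma_i\partial_ih)+O(\eta),\tag{3.6}$$
and that $\|\nabla Up\|_{L^2(S)}\le C\eta$.

*Step 3: expansion to second order.* Let $w\in C_c^\infty(B_1)$ vanish on $\partial\Gamma$. Construct $\tilde w,J_w',s_w'$ as in Step 2, using the primed fields. Then $\tilde w\in H^1_0(\Omega\cap B_1)$.

Test the equation of an $n$-solution $v$ with $\tilde w$. Since $v$ vanishes outside $B'$, the adjoint form of (3.5), together with (3.3) and (3.4), gives
$$\mathcal B(w,v):=\int\nabla w\cdot b\nabla v=\int_{B'}\Big[(\varsigma_l'\nabla\partial_lw)\cdot\nabla v-(J_w'+s_w')\cdot a\nabla v\Big]+O(\eta^2\|v\|).\tag{3.7}$$
By Caccioppoli's inequality,
$$|\mathcal B(w,v)|\le C_w\eta\|v\|.\tag{3.8}$$

Now take $v=Up$. The integrand in (3.7) has $L^1(S)$ norm $O(\eta^2)$, term by term. So we may discard $s_w'$ and integrate over $\Gamma$. We claim that inserting (3.6) gives
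$$\mathcal B(w,Up)=\int_\Gamma\Big[(\varsigma_l'\nabla\partial_lw)\cdot\nabla h-J_w'\cdot b\nabla h\Big]+O(\eta^2).\tag{3.9}$$
Apart from products of two $O(\eta)$ factors, the omitted terms are, up to sign,
$$\int_\Gamma(\varsigma_l'\nabla\partial_lw)\cdot\nabla\varphi_i\,\partial_ih,\qquad\int_\Gamma\varphi_l'\nabla\partial_lw\cdot\big(\nabla\cdot(\varsigma_i\partial_ih)\big),\qquad\int_\Gamma\nabla(\hat\varphi_l'\partial_lw)\cdot\big(\nabla\cdot(\varsigma_i\partial_ih)\big).$$
The first two are $O(\eta^2)$ by (3.2). The third occurs only in the boundary case. There, apply (3.3) to the skew $H^1$ field $1_\Gamma(\varsigma_i-\hat\varsigma_i)\partial_ih$. This replaces $\varsigma_i$ by $\hat\varsigma_i$, after which both factors are $O(\eta)$.

This proves (3.9). Its main term is a bounded linear function of $\ell\in\mathcal H$, smooth in $m$.

*Step 4: Taylor functionals.* Let $\mathcal L=-\nabla\cdot b\nabla$. Let $\mathsf G_b(x,y)$ be its Dirichlet Green function on $\Gamma$, or its fundamental solution if $\Gamma=\mathbb R^d$. For each monomial $x^\alpha$ of $\mathbb X$, put $\mathsf g_\alpha(y)=\partial_x^\alpha\mathsf G_b(0,y)$.

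We use the following classical constant-coefficient facts. The function $\mathsf g_\alpha$ is smooth in $b$ and in $y\in\overline\Gamma\setminus\{0\}$. Away from $0$ it satisfies $\mathcal L^*\mathsf g_\alpha=0$ and vanishes on $\partial\Gamma$. It is homogeneous of degree $2-d-|\alpha|$, except when $\Gamma=\mathbb R^2$ and $\alpha=0$. In that case $\mathsf g_0(K\cdot)-\mathsf g_0$ is constant.

Fix $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$, and define
$$T_bv=\sum_\alpha\frac{x^\alpha}{\alpha!}\int_\Gamma v\,\mathcal L^*\big((1-\chi)\mathsf g_\alpha\big),\qquad T(m)=T_{b(m)}.$$
The kernels are bounded and supported in $B_{1/2}\setminus B_{1/4}$.

Suppose $h$ is $b$-harmonic in $\Gamma\cap B_1$ and vanishes on $\partial\Gamma$. Choose $\chi_1\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Integration by parts shows that the $\alpha$-th integral is $\int_\Gamma\mathsf g_\alpha\mathcal L(\chi_1h)=\partial^\alpha h(0)$. Thus
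$$T_bh=\pi h,\tag{3.10}$$
which completes (1).

By homogeneity, the coefficient of $x^\alpha/\alpha!$ in $(T_b\mathsf D-\mathsf DT_b)v$ equals $\int_\Gamma v\,\mathcal L^*w_\alpha$, where
$$w_\alpha=K^{j-|\alpha|}\big(\chi-\chi(K\cdot)\big)\mathsf g_\alpha.$$
In the exceptional case, a constant multiple of $\chi(K\cdot)$ is added to $w_0$. In every case $w_\alpha$ is smooth on $\overline\Gamma$ and vanishes on $\partial\Gamma$. Extend it to $C_c^\infty(B_{3/4})$ by a fixed linear extension operator.

In the boundary case $v$ vanishes for $x_d<-\omega$. The Poincaré and Caccioppoli inequalities bound the integral of $v\,\mathcal L^*w_\alpha$ outside $\Gamma$ by $C\omega\|v\|$. Hence, in both cases,
$$\int_\Gamma v\,\mathcal L^*w_\alpha=\mathcal B(w_\alpha,v)+O(\eta^2\|v\|).\tag{3.11}$$

Finally, $m_{n-1}-m_n=\int\rho(x)(\nabla\ell)(x/K)\,dx$ is a bounded linear function of $\ell\in L^2(B_2)$. So, in operator norm,
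$$T_{n-1}-T_n=T'(m)[m_{n-1}-m_n]+O(\eta^2).\tag{3.12}$$
Now (3.8), (3.11) and (3.12) give (2). For (3), use (3.9) in place of (3.8), and apply (3.12) to $\mathsf DUp=1_\Gamma\mathsf Dh+O(\eta)$. The terms linear in $\ell$ define $\Lambda_j(m)$.

*Step 5: contraction.* Suppose $v$ is $b$-harmonic in $\Gamma\cap B_1$, vanishes on $\partial\Gamma$ and outside $\Gamma$, and satisfies $\|v\|\le1$ and $T_bv=0$. Its Taylor polynomial of degree $j$ is $b$-harmonic, so it vanishes by (3.10). Constant-coefficient regularity gives $\|\mathsf Dv\|\le C_0/K$ with $C_0=C_0(d,\lambda,k)$. Fix $K\ge4C_0$.

Suppose (4) fails for every choice of $c_0$ and $C$. Then there are configurations with $|m|+\eta\to0$, and solutions $v_i$ with $\|v_i\|=1$, $\|\mathsf Dv_i\|>1/2$ and $T_{b_i}v_i\to0$. Pass to a subsequence with $b_i\to b$ and $v_i\to v$, weakly in $H^1_{\rm loc}(B_1)$ and strongly in $L^2_{\rm loc}(B_1)$.

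The limit vanishes outside $\Gamma$. It is $b$-harmonic in $\Gamma\cap B_1$ by (3.8), and $T_bv=0$. Hence $\|\mathsf Dv\|\le1/4$, a contradiction. ∎

## 4. Proof of Theorem 2

For each $j\le k+1$, take the diagonal block of $\Lambda_j(m)$ on the homogeneous polynomials of degree $j$. Let $\Lambda(m)$ be the direct sum of these blocks, extended from small $m$ to a bounded Lipschitz function. Apply Lemma 3 with a small $\delta=\delta(d,\lambda,k)$, and put $r_*=\varepsilon K^{n_*}$.

Fix $j$ and integers $n_*\le n_0\le n_1\le N$. For a solution $u$ in $B_{K^{n_1}}$ and $n_0\le n\le n_1$, write
$$u_n=K^{-jn}u(K^n\cdot),\qquad p_n=T_nu_n=p_n'+q_n,\qquad z_n=u_n-U_np_n.$$
Here $q_n$ is homogeneous of degree $j$ and $p_n'$ has lower degree. Put $y_n=|p_n'|+\|z_n\|$ and $M=\max_n\|u_n\|$.

**Lemma 5.** *If $\delta$ is small, then, with $C=C(d,\lambda,k)$,*
$$\|y\|_{\ell^2}\le C\big(|p'_{n_0}|+\|z_{n_1}\|+\delta M\big),\qquad\max_n|q_n-q_{n_1}|\le C\delta M,\tag{4.1}$$
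$$M\le C\big(|p'_{n_0}|+|q_{n_1}|+\|z_{n_1}\|\big).\tag{4.2}$$

**Proof.** Lemma 4(2) gives $p_{n-1}=\mathsf Dp_n+O(\eta_nM)$. Since $\mathsf D$ expands the lower degrees by a factor of at least $K$,
$$|p_n'|\le\tfrac12|p_{n-1}'|+C\eta_nM.$$

Next,
$$z_{n-1}=\mathsf Dz_n+(\mathsf DU_np_n-U_{n-1}p_{n-1}).$$
The bracket is $O((\eta_n+\eta_{n-1})M)$, by Lemma 4(1), the relation $\mathsf Dh_b=h_b\mathsf D$, and $|b_n-b_{n-1}|\le C\eta_n$. Lemma 4(1) also gives $|T_nz_n|\le C\eta_nM$. So Lemma 4(4) yields
$$\|z_{n-1}\|\le\tfrac12\|z_n\|+C(\eta_n+\eta_{n-1})M.$$
Sum the first recursion upward and the second downward. Young's convolution inequality and (2.1) give the first bound in (4.1). In particular $\|y\|_{\ell^2}\le CM$.

Now apply Lemma 4(3) to $U_np_n$ and Lemma 4(2) to $z_n$, and take the part of degree $j$. Since $\mathsf D$ is the identity in that degree,
$$q_{n-1}=(I+L_n)q_n+f_n,\qquad|f_n|\le C(\eta_n^2M+\eta_ny_n).$$
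Cauchy–Schwarz gives $\sum|f_n|\le C\delta M$. Variation of constants and the product bound in (2.1) then prove the second bound in (4.1).

Finally, $M\le C\max_n(|q_n|+y_n)$. Insert (4.1) and absorb the term $C\delta M$ to obtain (4.2). ∎

**Construction of $\Psi$.** Take $n_0=n_*$, and consider the solutions with $u_{n_1}=U_{n_1}p$ for $p\in\mathbb X$. By Lemma 4(1), they satisfy $|p|\le CM$ and $\|z_{n_1}\|\le C\delta M$. So (4.2) gives
$$|p|\le CM\le C\big(|p'_{n_0}|+|q_{n_1}|\big).$$
The linear map $p\mapsto p'_{n_0}+q_{n_1}$ on $\mathbb X$ is therefore injective, hence bijective.

Let $P\in\mathcal P_k$ be homogeneous of degree $j\ge1$, and put $q=\pi P$. Choose $u$ as above with $p'_{n_0}=0$ and $q_{n_1}=q$. Then $M\le C|q|$, and (4.1) gives $\|y\|_{\ell^2}+\max_n|q_n-q|\le C\delta|q|$. By Lemma 4(1),
$$\|u_n-1_\Gamma P\|\le C\big(y_n+|q_n-q|+(\eta_n+|m_n|)|q|\big)\le C\delta|q|.\tag{4.3}$$

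If $N<\infty$, take $n_1=N$ and set $\Psi P=u$. If $N=\infty$, let $n_1\to\infty$ and take a subsequential limit, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Do this on a homogeneous basis and extend linearly. In the interior case let $\Psi$ fix the constants.

The set $(K^{-n}\Omega\,\triangle\,\Gamma)\cap B_1$ has measure at most $C\eta_n^2$. So (4.3) and the equivalence of norms on polynomials give
$$\|\Psi P-P\|_r\le C\delta\|P\|_r\qquad(P\in\mathcal P_k,\ K^{n_*}\le r\le K^N).\tag{4.4}$$
This proves (a).

**Proof of (b).** Use Lemma 5 with $j=k+1$, $n_0=n_*$, and $n_1$ the largest integer with $K^{n_1}\le R$. For $v=\Psi P$, estimate (4.4) and Lemma 4(1) give
$$|p_n(v)-\pi P_n|+\|z_n(v)\|\le C\delta\|P_n\|.$$
Here $\|P_n\|$ is comparable to $\|v_n\|$, and $\pi P_n$ has degree at most $k$. This has two consequences:

- The map $P\mapsto p'_{n_0}(\Psi P)$ is injective. By dimension, it is a bijection onto the lower-degree part of $\mathbb X$.
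- $|q_{n_1}(v)|+\|z_{n_1}(v)\|\le C\delta\|v_{n_1}\|$.

Given $u$, choose $P$ so that $p'_{n_0}(u-v)=0$. By (4.2),
$$M(u-v)\le C\|u_{n_1}\|+C\delta\|v_{n_1}\|\le C\|u_{n_1}\|+C\delta M(u-v).$$
Absorbing the last term proves the first estimate in (b) for $r\le K^{n_1}$. Estimate (4.4) extends it to $r\le R$ and gives $\|v\|_{2R}\le C\|u\|_R$.

The gradient estimate follows from the Caccioppoli and Poincaré inequalities. In the boundary case, $u$ vanishes on a fixed fraction of $B_R$. In the interior case, first subtract the mean of $u$, which does not change $u-v$.

The same argument with smaller $j$ handles smaller values of $k$.

**Proof of (c).** Let $N=\infty$, and let $P$ be one of the homogeneous basis elements. The limit $\Psi P$ inherits the bound on $\|y\|_{\ell^2}$, so $y_n\to0$.

Almost surely, $n_*(\delta')<\infty$ for every $\delta'\in(0,\delta)$. In particular $\eta_n\to0$ and $m_n\to0$. Apply (4.1) to the approximating solutions on $[n_*(\delta'),n_1]$ and pass to the limit. This gives $|q_n-q|\le C\delta'|q|$ for $n\ge n_*(\delta')$. So the middle expression in (4.3) tends to zero, and $\|\Psi P-P\|_r=o(r^{\deg P})$.

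The polynomial chosen in (b) is determined by $p'_{n_*}(u)$, so it does not depend on $R$. Letting $R\to\infty$ in (b), along a suitable sequence, proves the Liouville statement. ∎

In the interior case, $X_e=e\cdot x+\varepsilon\phi_e(x/\varepsilon)$ satisfies $\|X_e-e\cdot x\|_r=o(r)$, because $\operatorname{osc}(t,0)\to0$. Part (c) with $k=0$ therefore shows that $\Psi(e\cdot x)-X_e$ is constant.

## 5. Proof of Theorem 1

We return to the original units. Choose coordinates so that a boundary point nearest to $x_0$ is the origin, with inner normal $e_d$. Put $t=|x_0|$.

We use Theorem 2 with $k=1$ twice: in the boundary case at $0$, with modulus $C\omega$, and in the interior case at $x_0$. Below, $\Psi$, $\mathcal P_1$ and $\bar R$ refer to the boundary case, and $|P|$ is the size of the slope of $P\in\mathcal P_1$.

We will choose first $c\le\bar R/4$ and then $\kappa$ small. Let $r_*$ be the maximum of the two radii from Theorem 2 and the two radii beyond which the rescaled oscillations around $0$ and $x_0$ are at most $\kappa^3$. It is admissible by Lemma 3 and stationarity. We may assume $r_*\le c$.

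For Lipschitz $g$, let $Y_s[g]$ be the $a^\varepsilon$-harmonic function in $\Omega\cap B_s$ with boundary values $g$.

*Step 1: two preliminary estimates.* For $r_*\le s\le2\operatorname{diam}\Omega$ and $|e|\le1$,
$$\|Y_s[e\cdot x]-e\cdot x\|_s\le C\kappa s.\tag{5.1}$$
To see this, normalize $\varphi=X_e-e\cdot x$ to have mean zero on $B_{2s}$. Let $\psi$ be a cutoff of width $\kappa^2s$ that equals $1$ near $\partial(\Omega\cap B_s)$. Caccioppoli's inequality gives
$$\int|\nabla(\psi\varphi)|^2\le C\int\big(\psi^2+|\nabla\psi|^2|\varphi|^2\big)\le Cs^d(\kappa^2+\kappa^{-4}\kappa^6).$$
The function $Y_s[e\cdot x]-X_e$ is $a^\varepsilon$-harmonic with boundary values $-\psi\varphi$. The energy and Poincaré inequalities now give (5.1). In particular, $\|\Phi_e-e\cdot x\|_{L^2(\Omega)}\le C\kappa$.

Next let $r_*\le r\le c$ and $s_i=2^{i+1}r$, $i\geq0$, stopping at the first $s_i>\operatorname{diam}\Omega$. Suppose $\|Y_{s_i}[g]-g\|_{s_i}\le\tau_is_i$ for all these $i$. Each difference $Y_{s_{i+1}}[g]-Y_{s_i}[g]$ is a solution in $B_{s_i}$. Apply Theorem 2 to it at radius $\min(s_i,\bar R)$, sum over $i$, and use Caccioppoli's inequality. We obtain $P\in\mathcal P_1$ such that $f=Y_\infty[g]-Y_{2r}[g]-\Psi P$ satisfies
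$$\|\nabla f\|_r+r^{-1}\|f\|_r\le C\sum_i2^{-i}\tau_i,\qquad|P|\le C\sum_i\tau_i.\tag{5.2}$$

*Step 2: the boundary point.* The restriction of $x_d$ to $\partial\Omega$ has an extension $g$ with $g(0)=0$ and $|\nabla g(x)|\le C\omega(|x|)$. Near $0$, one takes the function whose graph is $\partial\Omega$.

We have $Y_\infty[g]=\Phi_{e_d}$, and the energy estimate allows $\tau_i=C\omega(s_i)$. It also gives $\|\nabla Y_{2r}[g]\|_r+r^{-1}\|Y_{2r}[g]\|_r\le C\omega(r)$. So (5.2) provides a number $Q_r$ (a square matrix for systems) with
$$\|\nabla(\Phi_{e_d}-\Psi(Q_rx_d))\|_r+r^{-1}\|\Phi_{e_d}-\Psi(Q_rx_d)\|_r\le C\omega^*(r).$$
Comparing neighboring radii by means of Theorem 2(a), we find
$$|Q_r-Q_c|\le C\int_0^c\omega^*(s)\frac{ds}s=C\int_0^c\omega(s)\frac{ds}s+C\omega^*(c).$$
The right side tends to $0$ with $c$.

At radius $c$, Theorem 2(a) and (5.1) show that the least singular value of $Q_c$ is at least
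$$\tfrac{10}{11}\big(1-C\omega^*(c)-C\kappa c^{-1-d/2}\big).$$
Choose $c$, and then $\kappa$, so small that $|Q_r^{-1}|\le2$ for $r_*\le r\le c$. From now on constants may depend on $c$, but not on $\kappa$.

It follows that for each such $r$ and each $P\in\mathcal P_1$ there is $e$ with
$$\|\nabla(\Psi P-\Phi_e)\|_r+r^{-1}\|\Psi P-\Phi_e\|_r\le C\omega^*(r)|P|.\tag{5.3}$$
The polynomial in Theorem 2(b) satisfies $|P|\le C\|\nabla u\|_R$. Hence Theorem 2 and (5.3) prove both estimates of Theorem 1 for balls centered at $0$.

*Step 3: interior balls.* Put $t'=\min(t,c/2)$, and suppose $t'\ge2r_*$. We claim there is a linear map $e\mapsto\tilde e$ with
$$\|\Phi_{\tilde e}-e\cdot x\|_{x_0,t'}\le C\kappa t'|e|.\tag{5.4}$$
It suffices to treat basis vectors $e$. If $t\ge c/2$, take $\tilde e=e$ and use (5.1).

If $t<c/2$, use (5.1) and (5.2) with $g=e\cdot x$, $r=2t$ and $\tau_i=C\kappa$. They give $P$ with
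$$\|\Phi_e-e\cdot x-\Psi P\|_{2t}\le C\kappa t,\qquad|P|\le C\kappa\log(1/t).$$
By (5.3), we may replace $\Psi P$ by some $\Phi_{e'}$ at the cost of $C\kappa t\,\omega^*(t)\log(1/t)$. The factor $\omega^*(t)\log(1/t)$ is bounded, because
$$\omega^*(t)\le\omega(\sqrt t)+\omega(1)\sqrt t,\qquad\omega(s)\log(1/s)\le\int_0^1\omega(r)\frac{dr}r.$$
So $\tilde e=e-e'$ satisfies (5.4).

Up to an additive constant, $\Phi_{\tilde e}-X_e$ has norm at most $C\kappa t'|e|$ on $B_{t'}(x_0)$. The interior case of Theorem 2 therefore gives a linear map $E$, with $|E|\le C\kappa$, such that
$$\|\nabla\Phi_{\tilde e}-\nabla X_{e+Ee}\|_{x_0,r}\le C\frac r{t'}|e|\qquad(r_*\le r\le t'/2).$$
Choose $\kappa$ so that $|E|\le1/2$. Then every $\nabla X_e$ is within $C(r/t')|e|$ of some $\nabla\Phi_{e'}$ on $B_r(x_0)$.

Write $\operatorname{Exc}(v;r)=\inf_e\|\nabla v-\nabla\Phi_e\|_{x_0,r}$. Let $v$ be $a^\varepsilon$-harmonic in $B_s(x_0)$, with $r_*\le r\le s\le t'/2$. Apply the interior case of Theorem 2 to $v$ and to each $v-\Phi_e$, and use the preceding approximation. This yields
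$$\|\nabla v\|_{x_0,r}\le C\|\nabla v\|_{x_0,s},\qquad\operatorname{Exc}(v;r)\le C\frac rs\operatorname{Exc}(v;s).\tag{5.5}$$

*Step 4: conclusion.* We may assume $r\le R/16$. If $R<8t$, apply (5.5) with $s=R/16$.

If $R\ge8t$, put $s=\max(r,t/2)$. Then
$$B_s(x_0)\subset B_{3s}\subset B_{R/2}\subset B_R(x_0).$$
Step 2 gives both estimates of Theorem 1 at radius $s$. If $s=r$, we are done. Otherwise $s=t'/2$, and we conclude using (5.5) and the inequality $(r/s)\,\omega^*(s)\le\omega^*(r)$. ∎
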